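\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{priorResults}{Theorem}
\renewcommand{\thepriorResults}{\Alph{priorResults}}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\bi}{\mathbf i}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\ad}{\operatorname{ad}}

\title[Incidences and $\ell^p$ improving in nilpotent groups]{Lattice incidences and $\ell^p$-improving inequalities in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a graded nilpotent group, of any step, with generators $a_1,\dots,a_r$ and homogeneous dimension $Q$. Suppose that a finite set $\Omega\subset\Gamma$ of diameter at most $N$ has, for each $l$, an average of at least $D$ points on the cosets of $\langle a_l\rangle$ that it meets. We prove that
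\[
|\Omega|\gtrsim_\epsilon N^{-\epsilon}D^{Q}.
\]
The exponent is sharp. This is a discrete counterpart of the theorem of Tao and Wright on $L^p$ improving along curves. For the Heisenberg group it is the Szemer\'edi--Trotter bound for lattice points. As a consequence, we find all the $\ell^p$ improving norms of the averages along $n\mapsto a_1^na_2^{-n}$, up to a factor $N^\epsilon$. The proof measures the entropy of $\Omega$ on a multi-parameter family of congruence subgroups, and uses no exponential sums.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns $\ell^p$ improving inequalities for averages along discrete curves, and the incidence estimates behind them. For continuous curves the theory is essentially complete. Christ \cite{C} treated the moment curve, and Tao and Wright \cite{TW} showed that in general the range of exponents can be read off from the commutators of two vector fields.

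In the discrete setting the sharp results have been found one example at a time. Kesler and Lacey \cite{KL} and Hughes \cite{H} proved scale free inequalities for spheres, and Han and Yang \cite{HY} reached the sharp range, with a loss of $\lambda^\epsilon$ in the radius $\lambda$. Sharp ranges are also known for the squares \cite{HLY} and the paraboloid \cite{DDL}. These examples are all quadratic. In higher degree, Han, Kova\v c, Lacey, Madrid and Yang \cite{HKLMY} obtained a partial range from the Vinogradov mean value theorem \cite{BDG,W}, and Dendrinos, Hughes and Vitturi \cite{DHV} obtained subcritical estimates by Christ's method. On noncommutative groups, the circle method has been carried out in step two \cite{P,IMMS}.

Our main results give sharp exponents on nilpotent groups of every step.

We recall the continuous case, in the setting that we will use. Let $\g$ be a nilpotent Lie algebra over $\mathbb Q$, of dimension $d$ and step $s$. Let it be generated by $X_1,\dots,X_r$, where $r\ge2$, and assume that these are linearly independent modulo $[\g,\g]$. For a word $w=(l_1,\dots,l_j)$ put
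\[
X_w=[X_{l_1},[X_{l_2},\dots,X_{l_j}]\cdots],
\]
and let $\deg w\in\mathbb N_0^r$ count the occurrences of each letter. A \emph{frame} is a set $I$ of $d$ words for which the $X_w$ form a basis of $\g$. Set $\deg I=\sum_{w\in I}\deg w$. There are finitely many frames. We use multi-index notation for powers.

\begin{priorResults}[Tao, Wright \cite{TW}]\label{t:TW}
Let $r=2$, and let $\Omega$ be a set of positive measure near the identity of the real Lie group of $\g$. Let $\alpha_l$ be the average length of $\Omega$ on the cosets of $\exp\mathbb RX_l$ that it meets. Then, for all $\epsilon>0$,
\[
|\Omega|\gtrsim_\epsilon(\alpha_1\alpha_2)^\epsilon\max_I\ (\alpha_1,\alpha_2)^{\deg I}.
\]
\end{priorResults}

\noindent Stovall \cite{S} extended this to $r\geq3$.

Turn to the discrete case. Make $\g$ a group by the Baker--Campbell--Hausdorff formula. Put $a_l=\exp X_l$, and let $\Gamma$ be the group generated by $a_1,\dots,a_r$. An \emph{$l$-line} is a coset $\omega\langle a_l\rangle$, and $\pi_l\Omega$ is the set of $l$-lines that meet $\Omega\subset\Gamma$. We say that $\Omega$ is \emph{$N$-bounded} if $|t|\le N$ whenever $\omega$ and $\omega a_l^t$ both lie in $\Omega$. Every set of diameter at most $N$ in the word metric is $N$-bounded.

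When $\Gamma$ is the Heisenberg group, the $1$-lines and $2$-lines may be viewed as points and lines in the plane, and the elements of $\Gamma$ as incidences. So the model for a discrete theory is this theorem.

\begin{priorResults}[Szemer\'edi, Trotter \cite{ST}]\label{t:ST}
The number of incidences between a set $P$ of points and a set $L$ of lines in the plane is $O\bigl((|P||L|)^{2/3}+|P|+|L|\bigr)$.
\end{priorResults}

Our first main result holds for every $\Gamma$. Implied constants depend on $\g$, on $X_1,\dots,X_r$, and on any indicated parameters.

\begin{theorem}\label{t:main}
Let $\epsilon>0$ and $N\ge2$. Let $\Omega\subset\Gamma$ be finite, non-empty and $N$-bounded. Assume that $D_l:=|\Omega|/|\pi_l\Omega|\ge N^\epsilon$ for $1\le l\le r$. Then
\begin{equation}\label{e:main}
|\Omega|\gtrsim_\epsilon N^{-\epsilon}\min_I\ (D_1,\dots,D_r)^{\deg I}.
\end{equation}
\end{theorem}

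The estimate is sharp in two cases. Call $\Gamma$ \emph{graded} if $\g=\bigoplus_j\g_j$, where $\g_j$ is spanned by the words of length $j$. Then every frame has total degree
\[
Q=\sum_jj\dim\g_j,
\]
and \eqref{e:main} gives $|\Omega|\gtrsim N^{-\epsilon}(\min_lD_l)^Q$. Call $\Gamma$ \emph{multigraded} if $\g$ is the direct sum of the spans of the words of each degree in $\mathbb N_0^r$. Then every frame has the same degree $(Q_1,\dots,Q_r)$, and \eqref{e:main} gives $|\Omega|\gtrsim N^{-\epsilon}\prod_lD_l^{Q_l}$. Free nilpotent groups are multigraded.

For two families of lines, the theorem takes the form of Theorem~\ref{t:ST}.

\begin{corollary}\label{c:inc}
Let $r=2$ and $\epsilon>0$. Let $E_l$ be a finite set of $l$-lines, and let $\Omega$ be an $N$-bounded set with $\pi_l\Omega\subset E_l$ for $l=1,2$. If $\Gamma$ is graded, then
\begin{equation}\label{e:graded}
|\Omega|\lesssim_\epsilon N^\epsilon\max_l|E_l|\cdot\min_l|E_l|^{\frac1{Q-1}}.
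\end{equation}
If $\Gamma$ is multigraded, then
\begin{equation}\label{e:multi}
|\Omega|\lesssim_\epsilon N^\epsilon\Bigl\{|E_1|^{\frac{Q_1}{Q-1}}|E_2|^{\frac{Q_2}{Q-1}}+|E_1|+|E_2|\Bigr\}.
\end{equation}
\end{corollary}

This has content already for abelian averages. For instance, every finite set $E\subset\Z^k$ satisfies
\begin{equation}\label{e:moment}
\bigl|\{(x,n)\in E\times[1,N]: x+(n,n^2,\dots,n^k)\in E\}\bigr|\lesssim_\epsilon N^\epsilon|E|^{1+\frac2{k(k+1)}}.
\end{equation}
For $k=2$ this follows from Theorem~\ref{t:ST}. We have not found it in the literature for any $k\ge3$. It is stronger than the corresponding $\ell^p$ improving inequality, which reaches this bound only when $|E|$ is about $N^{k(k+1)/2}$.

Our second main result concerns averages. Let $r=2$, and let $K\subset\Gamma$ be the kernel of the homomorphism to $\Z$ that sends both $a_1$ and $a_2$ to $1$. The polynomial curve $\gamma(n)=a_1^na_2^{-n}$ lies in $K$. For a function $f$ on $K$, define
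\[
A_Nf(x)=\frac1N\sum_{n=1}^Nf(x\gamma(n)).
\]

\begin{theorem}\label{t:improve}
Let $\Gamma$ be graded, with $r=2$. For $1\le p_1,p_2\le\infty$ with $\frac1{p_1}+\frac1{p_2}\ge1$, put
\[
\sigma=\min\Bigl\{(Q-1)\Bigl(\frac1{p_1}+\frac1{p_2}-1\Bigr),\ \frac1{p_1},\ \frac1{p_2}\Bigr\}.
\]
Then, for all $\epsilon>0$,
\begin{equation}\label{e:improve}
N^{-\sigma}\lesssim\|A_N\|_{p_1\to p_2'}\lesssim_{\epsilon,p_1,p_2}N^{-\sigma+\epsilon}.
\end{equation}
In particular, for $1\le p\le2$, the bound $\|A_N\|_{p\to p'}\lesssim_\epsilon N^{(Q-1)(1-\frac2p)+\epsilon}$ holds for all $\epsilon>0$ if and only if $p\ge2-\frac1{Q-1}$.
\end{theorem}

The natural box of size $N$ in $K$ has about $N^{Q-1}$ points. So, apart from $N^\epsilon$, the last inequality is scale free in the sense of \cite{KL}. It extends to the triangle with vertices $(0,1)$, $(1,0)$ and $(\theta,\theta)$ in the $(1/p_1,1/p_2)$ plane, where
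\begin{equation}\label{e:theta}
\theta=\frac{Q-1}{2Q-3}.
\end{equation}
For the free groups of step $3$ and $4$, the critical indices are $p=17/9$ and $p=41/21$. The moment curve is the case in which $K$ is abelian, and there the range is the one proposed in \cite{HKLMY}. In general we know of no sharp mean value theorem for $\gamma$ on which to base a proof.

The proof of Theorem~\ref{t:main} takes a random point of $\Omega$, and follows its entropy through the subgroups generated by $a_1^{q^{i_1}},\dots,a_r^{q^{i_r}}$, for a large prime $q$. These are $q$-adic versions of the balls of \cite{TW}. Entropy is supplied by walks along lines, as in Christ's method of refinements \cite{C}. The difficulty is that the available steps depend on the position of the walk. The main observation is that, for most choices of $(i_1,\dots,i_r)$, this dependence is negligible at the scales that matter. This is the reason to vary the $r$ indices separately, even when the result concerns a single scale.

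Several other ideas are borrowed. Transversality modulo a prime goes back to Linnik \cite{Li}, and our chain of intermediate subgroups is similar to the flags of \cite{W,GLYZ}. Summing entropy over scales follows Hochman and Shmerkin \cite{HS}, and passing to Lipschitz functions follows Keleti and Shmerkin \cite{KS}. Combining a product structure with commutators is in the spirit of Einsiedler and Katok \cite{EK}.

The decomposition of the entropy is in \S\ref{s:decompose}, and the theorems are proved in \S\ref{s:proof}. The last section has the lower bounds, the examples, and the limits of the method.

\section{Decomposition}\label{s:decompose}

Throughout, $q>s$ is a prime that is large in terms of $\g$ and the $X_l$, and $\OO$ is the ring of rationals with denominator prime to $q$. The Baker--Campbell--Hausdorff formula of $\g$ has coefficients in $\OO$, see \cite{La}. Hence a Lie $\OO$-subalgebra $\Lambda\subset\g$ is a subgroup. Its ideals $q^m\Lambda$ are normal in $\Lambda$, and their cosets in $\Lambda$ are additive cosets. For $m\geq1$, the group law on $q^m\Lambda/q^{m+1}\Lambda$ is addition.

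Let $\xi_l$ be the linear form on $\g$ that vanishes on $[\g,\g]$, with $\xi_l(X_j)=\delta_{lj}$. It is a group homomorphism, and it maps $\Gamma$ to $\Z$. Write $[t]_i$ for the residue of $t$ modulo $q^i$. Let $\be_l$ be the $l$th unit vector of $\mathbb R^r$, and put $\be_l^*=(1,\dots,1)-\be_l$.

For $\bi\in\mathbb N_0^r$, let $\Lambda(\bi)$ be the Lie $\OO$-algebra generated by $q^{i_1}X_1,\dots,q^{i_r}X_r$. Thus
\begin{equation}\label{e:Lam}
\Lambda(\bi)=\sum_w\OO\,q^{\bi\cdot\deg w}X_w .
\end{equation}
These subgroups decrease in each index. We have $\Gamma\subset\Lambda(\mathbf 0)$ and $\xi_l(\Lambda(\bi))=q^{i_l}\OO$. Define
\[
\Phi(\bt)=\min_I\ \bt\cdot\deg I,\qquad\bt\in[0,\infty)^r.
\]

\begin{proposition}\label{p:balls}
The additive index of $\Lambda(\bi)$ in $\Lambda(\mathbf 0)$ is $q^{\Phi(\bi)}$. For integers $R,M\ge1$,
\begin{gather}
\label{e:in1}q^{sR}\Lambda(\bi)\subset\Lambda(\bi+R\be_l),\\
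\label{e:in2}\Lambda(\bi+M\be_l^*)\subset\OO q^{i_l}X_l+q^M\Lambda(\bi).
\end{gather}
\end{proposition}

\begin{proof}
The top exterior power of $\Lambda(\bi)$ is spanned by the elements $q^{\bi\cdot\deg I}\bigwedge_{w\in I}X_w$. For large $q$, the wedge products of any two frames differ by a unit of $\OO$. This gives the index. A word with $X_w\ne0$ has at most $s$ letters, which gives \eqref{e:in1}. Unless it is the word $(l)$, it contains a letter other than $l$, which gives \eqref{e:in2}.
\end{proof}

Let $\omega$ be a random element of a finite subset of $\Gamma$. Write $H$ for Shannon entropy to the base $q$, and put $\Gamma_l(i)=\langle a_l^{q^i}\rangle$. We need these quantities:
\begin{align*}
h(\bi)&=H\bigl(\omega\Lambda(\bi)\bigr),\\
u_l(i)&=H\bigl(\omega\Gamma_l(i)\bigm|\omega\Gamma_l(0)\bigr),\\
\chi_l(i)&=\mathbb E\max_c\mathbb P\bigl([\xi_l(\omega)]_{i+1}=c\bigm|\omega\Gamma_l(i)\bigr),\\
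\phi_l(\bi,M)&=H\bigl([\xi_l(\omega)]_{i_l+M}\bigm|\omega\Lambda(\bi)\bigr).
\end{align*}
The function $u_l$ records the branching of $\omega$ along an $l$-line, since
\begin{equation}\label{e:du}
u_l(i+1)-u_l(i)=H\bigl([\xi_l(\omega)]_{i+1}\bigm|\omega\Gamma_l(i)\bigr)\in[0,1].
\end{equation}
The functions $h$, $u_l$ and $\phi_l$ are Lipschitz in all of their indices, with a constant that depends only on $s$ and $d$. Indeed, by \eqref{e:in1}, a unit increase of one index splits a coset of $\Lambda(\bi)$ into at most $q^{sd}$ cosets.

The coset $\omega\Lambda(\bi)$ determines $[\xi_l(\omega)]_{i_l}$, so $0\le\phi_l(\bi,M)\le M$. Moreover $\phi_l$ decreases in $i_j$ for $j\ne l$. Hence the `dependence' term
\begin{equation}\label{e:E}
\mathcal E(\bi,M)=\sum_{l=1}^r\bigl\{\phi_l(\bi,M)-\phi_l(\bi+M\be_l^*,M)\bigr\}
\end{equation}
is non-negative. It measures how much the next $M$ digits along a line depend upon the next $M$ digits across it.

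We can arrange that $\chi_l$ is small wherever $u_l$ increases. Given a large $N$, take
\begin{equation}\label{e:nq}
n=\lceil(\log N)^{1/3}\rceil,\qquad N^{1/n}<q\le2N^{1/n}.
\end{equation}
Then $q$ and $n$ tend to infinity with $N$, and $n\log q\sim\log N$.

\begin{proposition}\label{p:uniform}
Let $\Omega$ be finite, non-empty and $N$-bounded, and let $D_l=|\Omega|/|\pi_l\Omega|$. There is a subset $\Omega'\subset\Omega$ so that, for $\omega$ uniformly distributed on $\Omega'$, and all $l$ and $0\le i<n$,
\begin{align}
\label{e:un}u_l(n)&\ge\log_qD_l-o(1),\\
\label{e:chi}\chi_l(i)&\le q^{u_l(i)-u_l(i+1)+o(1)}.
\end{align}
The terms $o(1)$ tend to zero as $N\to\infty$, uniformly in $\Omega$, $l$ and $i$.
\end{proposition}

\begin{proof}
The numbers $|\Omega\cap x\Gamma_l(i)|$, for $x\in\Omega$, lie between $1$ and $N+1$. By pigeonholing, there are numbers $c_{l,i}$ and a subset $\Omega'$ with $|\Omega'|\ge\beta|\Omega|$ such that
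\[
c_{l,i}\le|\Omega\cap x\Gamma_l(i)|<2c_{l,i},\qquad x\in\Omega',\ 1\le l\le r,\ 0\le i\le n.
\]
Here $\beta=(C\log N)^{-r(n+1)}$, which is $q^{-o(1)}$ by \eqref{e:nq}.

Put $c'_{l,i}=|\Omega'\cap\omega\Gamma_l(i)|$, so that $c'_{l,i}<2c_{l,i}$. At most $|\Omega|/c_{l,i}$ cosets of $\Gamma_l(i)$ meet $\Omega'$, and therefore
\[
\mathbb E\,(1/c'_{l,i})\le1/(\beta c_{l,i}).
\]
By Jensen's inequality, $H(\omega\mid\omega\Gamma_l(i))=\mathbb E\log_qc'_{l,i}=\log_qc_{l,i}+o(1)$. So $u_l(i+1)-u_l(i)=\log_q(c_{l,i}/c_{l,i+1})+o(1)$. On the other hand,
\[
\chi_l(i)\le\mathbb E\,\frac{2c_{l,i+1}}{c'_{l,i}}\le\frac{2c_{l,i+1}}{\beta c_{l,i}}.
\]
This proves \eqref{e:chi}.

Since $q^n>N$, the coset $\omega\Gamma_l(n)$ determines $\omega$. Hence $u_l(n)=H(\omega)-H(\omega\Gamma_l(0))\ge\log_q(\beta|\Omega|/|\pi_l\Omega|)$, which is \eqref{e:un}.
\end{proof}

Next is transversality. Put $L=2sdr$. For each integer $k$, let $l_k\in\{1,\dots,r\}$ be congruent to $k$ modulo $r$. Fix $\bi$. The Lie algebra $\bar\g=\Lambda(\bi)/q\Lambda(\bi)$ over $\mathbb F_q$ has dimension $d$, and is generated by the classes $\bar X_j$ of $q^{i_j}X_j$. For $\nu\in\mathbb F_q^L$ and $1\le k\le L$, put
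\begin{equation}\label{e:Y}
Y_k(\nu)=e^{-\nu_L\ad\bar X_{l_L}}\cdots e^{-\nu_{k+1}\ad\bar X_{l_{k+1}}}\bar X_{l_k}.
\end{equation}
Put $Y_k=0$ for $k>L$, and $W_k=Y_k-Y_{k+r}$. These are polynomials in $\nu$ of degree less than $s$.

\begin{lemma}\label{l:span}
For each $l$ there is a $\nu\in\mathbb F_q^L$ for which the vectors $W_k(\nu)$ with $l_k=l$ span the ideal of $\bar\g$ generated by $\bar X_l$.
\end{lemma}

\begin{proof}
These vectors lie in the ideal, and have the same span as the $Y_k(\nu)$ with $l_k=l$. The ideal is spanned by the elements $\ad\bar X_{j_1}\cdots\ad\bar X_{j_b}\bar X_l$ with $b<s$. Such an element is the coefficient of $t_1\cdots t_b$ in the polynomial
\[
e^{t_1\ad\bar X_{j_1}}\cdots e^{t_b\ad\bar X_{j_b}}\bar X_l .
\]
The degree is less than $q$, so each coefficient is a linear combination of values. Thus the ideal is spanned by vectors $g_1\bar X_l,\dots,g_d\bar X_l$, where each $g_e$ is a product of fewer than $s$ exponentials. Put $g_0=1$.

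Choose $\nu_L,\nu_{L-1},\dots$ in blocks of $r$ consecutive indices. With one block we can multiply the product in \eqref{e:Y} on the right by any one exponential. So $2s-2$ blocks are enough to change $g_{e-1}$ into $g_e$. Follow them with a block of zeros. It contains an index $k$ with $l_k=l$, and for that index $Y_k=g_e\bar X_l$. In all we use fewer than $2sd$ blocks.
\end{proof}

The next lemma is the main estimate. It says that each $q$-adic digit of $\Lambda(\bi)/\Lambda(\bi+R\be_l)$ carries as much entropy as a digit along an $l$-line.

\begin{lemma}\label{l:main}
Let $\bi\in\mathbb N_0^r$, $1\le l\le r$, $R\ge1$ and $M=sR$. There are integers $0\le m_1,\dots,m_d\le M$, with sum $\Phi(\bi+R\be_l)-\Phi(\bi)$, so that
\begin{multline}\label{e:local}
h(\bi+R\be_l)-h(\bi)\ge\sum_{e=1}^d\bigl\{u_l(i_l+m_e)-u_l(i_l)\bigr\}\\
-C\Bigl\{1+\mathcal E(\bi,M)+M\sum_{j=1}^r\chi_j(i_j)\Bigr\}.
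\end{multline}
The constant $C$ depends only on $r$, $s$ and $d$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda(\bi)$ and $\Lambda'=\Lambda(\bi+R\be_l)$. The additive group $\Lambda/\Lambda'$ is isomorphic to $\bigoplus_{e=1}^d\Z/q^{m_e}\Z$. By Proposition~\ref{p:balls}, the $m_e$ have the stated size and sum. The subalgebras
\[
\Lambda_m=\Lambda'+q^m\Lambda,\qquad0\le m\le M,
\]
decrease from $\Lambda$ to $\Lambda'$. So
\begin{equation}\label{e:chain}
h(\bi+R\be_l)-h(\bi)=\sum_{m=0}^{M-1}H(\omega\Lambda_{m+1}\mid\omega\Lambda_m).
\end{equation}
The additive quotient $V_m=\Lambda_m/\Lambda_{m+1}$ is an $\mathbb F_q$-vector space, of dimension $d_m=|\{e:m_e>m\}|$. Multiplication by $q^m$ induces a linear map $\rho_m$ from $\bar\g$ onto $V_m$.

A term of \eqref{e:Lam} whose word omits the letter $l$ lies in $\Lambda'$, so $\rho_m$ annihilates it. All other terms give elements of the ideal generated by $\bar X_l$. Hence $\rho_m$ maps this ideal onto $V_m$. By Lemma~\ref{l:span}, there is a set $S_m\subset\{k:l_k=l\}$ of cardinality $d_m$ for which
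\[
J_m(\nu)=\det\bigl(\rho_mW_k(\nu)\bigr)_{k\in S_m}
\]
is a non-zero polynomial. Its degree is at most $sd$. The set $S_m$ is not random.

\smallskip
\emph{The walk.} Put $\Theta_j=\OO q^{i_j}X_j+q^M\Lambda$, a subalgebra of $\Lambda$. Let $\omega_0$ have the law of $\omega$. Given $\omega_0,\dots,\omega_{k-1}$, choose $\omega_k$ according to the law of $\omega$ conditioned to lie in $\omega_{k-1}\Theta_{l_k}$. Each $\omega_k$ has the law of $\omega$, and all lie in $\omega_0\Lambda$.

For $1\le k\le L$, put $y_k=\xi_{l_k}(\omega_k)$. For $1-r\le k\le0$, put $y_k=\xi_{l_k}(\omega_0)$. Let $n_k=y_k-y_{k-r}$. A step in $\Theta_{j'}$ with $j'\ne j$ does not change $\xi_j$ modulo $q^{i_j+M}$. It follows that $q^{i_{l_k}}$ divides $n_k$, and that
\begin{equation}\label{e:walk}
\omega_k\in\omega_0\,a_{l_1}^{n_1}\cdots a_{l_k}^{n_k}\,q^M\Lambda,\qquad1\le k\le L.
\end{equation}
For $0\le m\le M$, define
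\[
y_k^m=[y_k]_{i_{l_k}+m},\qquad\mathcal F_m=(\omega_0,y_1^m,\dots,y_L^m).
\]
Then $\omega_0$ determines $\mathcal F_0$. By \eqref{e:walk}, $\mathcal F_m$ determines $\omega_Lq^m\Lambda$, and so also $\omega_L\Lambda_m$. Finally, $\mathcal F_1$ determines the vector $\nu\in\mathbb F_q^L$ with entries $\nu_k=[n_k/q^{i_{l_k}}]_1$.

\smallskip
\emph{The steps are nearly independent.} For $0\le m<M$, put
\[
b_k(m)=H(y_k^{m+1}\mid y_k^m,\ \omega_k\Lambda),\qquad
\kappa_m=\sum_{k=1}^Lb_k(m)-H(\mathcal F_{m+1}\mid\mathcal F_m).
\]
Since $\omega_k\Lambda=\omega_0\Lambda$, we have $H(y_k^{m+1}\mid\mathcal F_m)\le b_k(m)$. In particular $\kappa_m\ge0$. By the chain rule, $\sum_mb_k(m)=\phi_{l_k}(\bi,M)$.

By \eqref{e:walk}, the variables $\omega_0,y_1^M,\dots,y_{k-1}^M$ determine the coset $\omega_{k-1}\Theta_{l_k}$. The law of $\omega_k$, given the past, depends only on this coset. With $j=l_k$, we conclude from \eqref{e:in2} that
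\[
H(y_k^M\mid\omega_0,y_1^M,\dots,y_{k-1}^M)=H\bigl([\xi_j(\omega)]_{i_j+M}\bigm|\omega\Theta_j\bigr)\ge\phi_j(\bi+M\be_j^*,M).
\]
The left sides sum over $k$ to $H(\mathcal F_M\mid\mathcal F_0)$. Therefore
\begin{equation}\label{e:kappa}
\sum_{m=0}^{M-1}\kappa_m\le L\,\mathcal E(\bi,M).
\end{equation}

Let $\mathcal G_m$ consist of $\mathcal F_m$ together with the $y_k^{m+1}$ for $k\notin S_m$. Then
\begin{equation}\label{e:free}
\begin{split}
H(\mathcal F_{m+1}\mid\mathcal G_m)&\ge H(\mathcal F_{m+1}\mid\mathcal F_m)-\sum_{k\notin S_m}b_k(m)=\sum_{k\in S_m}b_k(m)-\kappa_m\\
&\ge d_m\bigl\{u_l(i_l+m+1)-u_l(i_l+m)\bigr\}-\kappa_m.
\end{split}
\end{equation}
The last inequality follows from \eqref{e:du}, because the coset $\omega\Gamma_l(i_l+m)$ determines both $\omega\Lambda$ and $[\xi_l(\omega)]_{i_l+m}$.

\smallskip
\emph{The steps are transverse.} We claim that
\begin{equation}\label{e:SZ}
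\mathbb P\bigl(J_m(\nu)=0\bigr)\le sdL\sum_{j=1}^r\chi_j(i_j).
\end{equation}
This is the Schwartz--Zippel argument. Put $P_L=J_m$, and let $P_{k-1}(\nu_1,\dots,\nu_{k-1})$ be the leading coefficient of $P_k$ as a polynomial in $\nu_k$. Then $P_0$ is a non-zero constant. If $J_m(\nu)=0$, there is a $k$ with $P_{k-1}\ne0$ and $P_k=0$ at $\nu$. Given $\omega_0,\dots,\omega_{k-1}$, this leaves at most $sd$ values for $\nu_k$, and hence for $y_k^1$. With $j=l_k$, the largest atom of the conditional law of $y_k^1$ has expectation
\[
\mathbb E\max_c\mathbb P\bigl([\xi_j(\omega)]_{i_j+1}=c\bigm|\omega\Theta_j\bigr)\le\chi_j(i_j).
\]
Here we used $\Gamma_j(i_j)\subset\Theta_j$ and the convexity of the maximum. Summing over $k$ proves \eqref{e:SZ}.

\smallskip
\emph{The endpoint determines the steps.} Let $1\le m<M$. Consider two outcomes of the walk with the same value of $\mathcal G_m$, and endpoints $\omega_L$ and $\omega_L'$. They have the same $\nu$. Their values of $y_k^{m+1}$ differ by $q^{i_{l_k}+m}\eta_k$, where $\eta_k\in\mathbb F_q$ vanishes for $k\notin S_m$. So, with $\eta_k=0$ for $k\le0$, their values of $n_k$ differ by $q^{i_{l_k}+m}(\eta_k-\eta_{k-r})$ modulo $q^{i_{l_k}+m+1}$.

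Move each of these changes to the right end of the product in \eqref{e:walk}. Conjugation by $\Lambda$ acts on the abelian group $q^m\Lambda/q^{m+1}\Lambda$ through the adjoint action on $\bar\g$. We find that $\omega_L^{-1}\omega_L'\in q^m\Lambda$, and
\[
\omega_L^{-1}\omega_L'\equiv q^m\sum_k(\eta_k-\eta_{k-r})Y_k(\nu)=q^m\sum_{k\in S_m}\eta_kW_k(\nu)\pmod{q^{m+1}\Lambda}.
\]
If $J_m(\nu)\ne0$, this element lies in $\Lambda_{m+1}$ only when all the $\eta_k$ vanish. Thus, on the event $J_m(\nu)\ne0$, the pair $(\mathcal G_m,\omega_L\Lambda_{m+1})$ determines $\mathcal F_{m+1}$. This event is itself determined by $\mathcal G_m$. Given $\mathcal G_m$, there are never more than $q^d$ values of $\mathcal F_{m+1}$. Hence
\begin{align*}
H(\omega\Lambda_{m+1}\mid\omega\Lambda_m)&\ge H(\omega_L\Lambda_{m+1}\mid\mathcal G_m)\\
&\ge H(\mathcal F_{m+1}\mid\mathcal G_m)-d\,\mathbb P\bigl(J_m(\nu)=0\bigr).
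\end{align*}

Insert this in \eqref{e:chain} for $1\le m<M$, and use \eqref{e:kappa}, \eqref{e:free} and \eqref{e:SZ}. By the definition of $d_m$,
\[
\sum_{m=0}^{M-1}d_m\bigl\{u_l(i_l+m+1)-u_l(i_l+m)\bigr\}=\sum_{e=1}^d\bigl\{u_l(i_l+m_e)-u_l(i_l)\bigr\}.
\]
The term $m=0$, which we have omitted, is at most $d$. This proves \eqref{e:local}.
\end{proof}

\section{Proof}\label{s:proof}

We begin with Theorem~\ref{t:main}. Suppose that it fails for some $\epsilon>0$. As $D_l\le N+1$, there is then a sequence of counterexamples $\Omega$ with $N\to\infty$. Pass to a subsequence along which $\log D_l/\log N\to\delta_l\in[\epsilon,1]$, and write $\delta=(\delta_1,\dots,\delta_r)$. To reach a contradiction, it suffices to show that, along a further subsequence,
\begin{equation}\label{e:goal}
\liminf\frac{\log|\Omega|}{\log N}\ge\Phi(\delta).
\end{equation}

Take $n$ and $q$ as in \eqref{e:nq}, and $\omega$ as in Proposition~\ref{p:uniform}. By the Lipschitz bounds and the Arzel\`a--Ascoli argument, we may assume that
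\[
n^{-1}h(\lfloor n\bt\rfloor),\qquad n^{-1}u_l(\lfloor nt\rfloor),\qquad n^{-1}\phi_l(\lfloor n\bt\rfloor,\lfloor n\tau\rfloor)
\]
converge locally uniformly to Lipschitz functions $\tilde h(\bt)$, $\tilde u_l(t)$ and $\tilde\phi_l(\bt,\tau)$. The first two are non-decreasing in each variable, and vanish at the origin. Define $\tilde{\mathcal E}(\bt,\tau)\ge0$ from the $\tilde\phi_l$ as in \eqref{e:E}. We have $h\le\log_q|\Omega|$, and by \eqref{e:un}, $U_l:=\tilde u_l(1)\ge\delta_l>0$. So \eqref{e:goal} will follow from
\begin{equation}\label{e:goal2}
\tilde h(1,\dots,1)\ge\Phi(U_1,\dots,U_r).
\end{equation}

\smallskip
The first point is that the dependence term is negligible almost everywhere. We have $0\le\tilde\phi_l(\cdot,\tau)\le\tau$. The part of the unit cube that lies outside its translate by $\tau\be_l^*$ has measure at most $r\tau$. Hence
\[
\int_{[0,1]^r}\tilde{\mathcal E}(\bt,\tau)\,d\bt\le r^2\tau^2.
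\]
Divide by $\tau$, and sum over $\tau=2^{-j}$. It follows that for almost every $\bt\in[0,1]^r$,
\begin{equation}\label{e:small}
\tilde{\mathcal E}(\bt,\tau)=o(\tau),\qquad\tau=2^{-j}\to0.
\end{equation}

The second point is a differential inequality. For almost every $\bt\in(0,1)^r$ at which all the derivatives $\tilde u_j'(t_j)$ are positive,
\begin{equation}\label{e:diff}
\partial_l\tilde h(\bt)\ge\tilde u_l'(t_l)\,\partial_l\Phi(\bt),\qquad1\le l\le r.
\end{equation}
By Rademacher's theorem, we may assume that $\tilde h$ and $\Phi$ are differentiable at $\bt$, and that \eqref{e:small} holds. Let $c=\frac14\min_j\tilde u_j'(t_j)$. For each small $\zeta>0$ we have $\tilde u_j(t_j+\zeta)-\tilde u_j(t_j)\ge2c\zeta$. So, for large $N$, there is an integer $i_j$ within $\zeta n+1$ of $nt_j$ with
\[
u_j(i_j+1)-u_j(i_j)\ge c.
\]
Letting $\zeta\to0$ slowly, we can choose these integers so that $\bi/n\to\bt$. By \eqref{e:chi}, $\chi_j(i_j)\to0$ for every $j$.

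Fix $\tau$, and apply Lemma~\ref{l:main} with $R=\lfloor n\tau/s\rfloor$. Divide by $n$, and pass to a subsequence along which each $m_e/n$ has a limit $\tau_e\in[0,\tau]$. We obtain
\begin{gather*}
\tilde h(\bt+\tfrac\tau s\be_l)-\tilde h(\bt)\ge\sum_{e=1}^d\bigl\{\tilde u_l(t_l+\tau_e)-\tilde u_l(t_l)\bigr\}-C\tilde{\mathcal E}(\bt,\tau),\\
\text{where}\quad\sum_{e=1}^d\tau_e=\Phi(\bt+\tfrac\tau s\be_l)-\Phi(\bt).
\end{gather*}
Now divide by $\tau/s$, and let $\tau=2^{-j}\to0$. This proves \eqref{e:diff}.

\smallskip
It remains to integrate. We change variables so that all the $\tilde u_l$ increase at a constant rate. For $0\le v\le1$, let $\psi_l(v)$ be the least $t$ with $\tilde u_l(t)=vU_l$. For $\mathbf v\in[0,1]^r$, put
\[
\psi(\mathbf v)=(\psi_1(v_1),\dots,\psi_r(v_r)),\qquad g(\mathbf v)=\tilde h(\psi(\mathbf v)).
\]
The map $\psi_l$ sends Lebesgue measure to $U_l^{-1}\tilde u_l'(t)\,dt$. This measure is absolutely continuous, and is carried by the set where $\tilde u_l'>0$. Two consequences follow.

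First, $\Phi$ is differentiable at $\psi(\mathbf v)$ for almost every $\mathbf v$. Its gradient there is $\deg I$ for some frame $I$, so
\begin{equation}\label{e:grad}
\sum_lU_l\,\partial_l\Phi(\psi(\mathbf v))\ge\Phi(U_1,\dots,U_r).
\end{equation}
Second, by Fubini's theorem, for almost every $(v_j)_{j\ne l}$ the inequality \eqref{e:diff} for the index $l$ holds almost everywhere on the line $t_j=\psi_j(v_j)$, $j\ne l$. Where $\tilde u_l'=0$, it holds because $\tilde h$ is non-decreasing. Integrating along such a line gives, for all $v<v'$,
\begin{equation}\label{e:line}
g|_{v_l=v'}-g|_{v_l=v}\ge\int_v^{v'}U_l\,\partial_l\Phi(\psi(\mathbf v))\,dv_l .
\end{equation}

Fix $0<\zeta<1$, and let $G(v)$ be the integral of $g$ over the cube $[v,v+\zeta]^r$. Then
\[
G(1-\zeta)-G(0)=\int_0^{1-\zeta}\sum_{l=1}^r\int_{[v,v+\zeta]^{r-1}}\bigl(g|_{v_l=v+\zeta}-g|_{v_l=v}\bigr)\prod_{j\ne l}dv_j\,dv .
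\]
This identity is clear for continuous $g$, and it extends to integrable $g$ by approximation in $L^1$. By \eqref{e:line} and \eqref{e:grad}, the right side is at least $(1-\zeta)\zeta^r\Phi(U_1,\dots,U_r)$. The left side is at most $\zeta^r\tilde h(1,\dots,1)$. Letting $\zeta\to0$ gives \eqref{e:goal2}, and Theorem~\ref{t:main} is proved.

\medskip
We turn to Corollary~\ref{c:inc}. In the multigraded case, either $|\Omega|\le N^\epsilon(|E_1|+|E_2|)$, or Theorem~\ref{t:main} applies and gives
\[
|\Omega|\gtrsim_\epsilon N^{-\epsilon}(|\Omega|/|E_1|)^{Q_1}(|\Omega|/|E_2|)^{Q_2}.
\]
As $Q_1+Q_2=Q$, this is \eqref{e:multi}.

In the graded case, assume by symmetry that $1\le|E_1|\le|E_2|$. Keep the $|E_1|$ lines of $E_2$ that contain the most points of $\Omega$, and let $\Omega^*$ be the part of $\Omega$ on these lines. Then
\[
D:=|\Omega^*|/|E_1|\ge|\Omega|/|E_2|,
\]
and $|\Omega^*|/|\pi_l\Omega^*|\ge D$ for $l=1,2$. Either $D\le N^\epsilon$, or Theorem~\ref{t:main} gives $D|E_1|\gtrsim_\epsilon N^{-\epsilon}D^Q$. In both cases $D\lesssim_\epsilon N^\epsilon|E_1|^{1/(Q-1)}$, which proves \eqref{e:graded}.

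\medskip
Last is the upper bound in Theorem~\ref{t:improve}. For finite sets $F_1,F_2\subset K$, put
\begin{equation}\label{e:Omega}
\Omega=\{xa_1^n: x\in F_2,\ 1\le n\le N,\ x\gamma(n)\in F_1\}.
\end{equation}
The homomorphism $\xi_1+\xi_2$ takes the value $n$ at $xa_1^n$. So $\Omega$ is $N$-bounded, each line contains at most $N$ of its points, and $|\Omega|=N\langle A_N\mathbf 1_{F_1},\mathbf 1_{F_2}\rangle$. The $1$-line through $xa_1^n$ contains $x$, and the $2$-line through it contains $x\gamma(n)$. Each line meets $K$ exactly once. Thus Corollary~\ref{c:inc} applies with $|E_1|=|F_2|$ and $|E_2|=|F_1|$.

We also have the trivial bound $|\Omega|\le N\min_l|F_l|$. Take its geometric mean with \eqref{e:graded}, giving \eqref{e:graded} the weight $\theta$ of \eqref{e:theta}. Since $1-\theta+\frac\theta{Q-1}=\theta$, the result is
\[
\langle A_N\mathbf 1_{F_1},\mathbf 1_{F_2}\rangle\lesssim_\epsilon N^{-\theta+\epsilon}(|F_1||F_2|)^\theta .
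\]
This is the restricted weak type form of \eqref{e:improve} at $(1/p_1,1/p_2)=(\theta,\theta)$, where $\sigma=\theta$.

On the boundary of the triangle with vertices $(1,0)$, $(0,1)$ and $(1,1)$, the upper bound in \eqref{e:improve} is Young's inequality. The point $(\theta,\theta)$ divides this triangle into three smaller ones, and $\sigma$ is affine on each. Taking geometric means gives the restricted weak type estimate at every point. At an interior point, apply the Marcinkiewicz theorem on a short segment through it, not parallel to an axis. As $\sigma$ is continuous, this costs only another factor of $N^\epsilon$.

\section{Complements to the Main Theorems}\label{s:complements}

The sharpness of our estimates is seen on boxes. Fix a frame $I$. For $T=(T_1,\dots,T_r)$ with $T_l\ge1$, let $B(T)$ be the set of elements of $\Gamma$ whose coordinate along $X_w$ is at most $T^{\deg w}$ in absolute value, for each $w\in I$. The set $\log\Gamma$ lies between two additive lattices of $\g$, see \cite[\S5.4]{CG}. So $|B(T)|\simeq T^{\deg I}$.

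Suppose that $\Gamma$ is multigraded, or that it is graded and the $T_l$ are equal. By the homogeneity of the group law, $B(T)a_l^t\subset B(CT)$ for $|t|\le T_l$. Hence $|\pi_lB(T)|\lesssim|B(T)|/T_l$. So $B(T)$ has $D_l\simeq T_l$, and \eqref{e:main} is sharp in these two cases, apart from $N^\epsilon$.

For the lower bound in \eqref{e:improve}, take $f_2$ and $f_1$ to be the indicators of $K\cap B(N,N)$ and $K\cap B(CN,CN)$. Both sets have about $N^{Q-1}$ points, and $A_Nf_1=1$ on the smaller one. This gives the first term in $\sigma$. Taking one of the two functions to be a point mass gives the other two terms.

The same bounds settle, up to the boundary, the range of the fractional integrals of Stein--Wainger type \cite{SW} along $\gamma$. For $0<\lambda<1$, let
\[
\mathcal J_\lambda f(x)=\sum_{n\ge1}n^{-\lambda}f(x\gamma(n)).
\]
For $f\geq0$, this is at least $N^{1-\lambda}A_Nf$ for every $N$, and at most a multiple of the sum of these terms over dyadic $N$. So in the setting of Theorem~\ref{t:improve}, $\mathcal J_\lambda$ maps $\ell^{p_1}$ to $\ell^{p_2'}$ if $\sigma>1-\lambda$, and does not if $\sigma<1-\lambda$.

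\smallskip
Two examples come from the Lie algebra with basis $X,Z_1,\dots,Z_k$, whose non-zero brackets are $[X,Z_j]=(j+1)Z_{j+1}$ for $j<k$. Identify the span of the $Z_j$ with $\mathbb Q^k$. Then
\[
e^{t\ad X}Z_1=(1,2t,\dots,kt^{k-1}),\qquad Q-1=k(k+1)/2.
\]

With $X_1=X$ and $X_2=X-Z_1$, the group is graded, and $\gamma(n)=(n,n^2,\dots,n^k)$. The group $K$ has finite index in $\Z^k$. Applying \eqref{e:graded} to the set \eqref{e:Omega}, on each coset of $K$, gives \eqref{e:moment}.

With $X_1=X$ and $X_2=Z_1$, the group is multigraded, with $Q_1=1+k(k-1)/2$ and $Q_2=k$. This is the discrete form of the restricted X-ray transform studied in \cite{CE}. Let $P\subset\Z^k\cap[0,N]^k$. Let $\mathcal L$ be a finite set of lines with directions $(1,2t,\dots,kt^{k-1})$, for integers $|t|\le N$. An incidence at $x$ in the direction $t$ corresponds to the element $xa_1^t$. Splitting $P$ among the finitely many cosets of $\Gamma\cap\Z^k$, we see from \eqref{e:multi} that the number of incidences is at most
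\[
C_\epsilon N^\epsilon\Bigl\{|P|^{\frac{k^2-k+2}{k^2+k}}|\mathcal L|^{\frac2{k+1}}+|P|+|\mathcal L|\Bigr\}.
\]
For $k=2$ the exponents are those of Theorem~\ref{t:ST}.

\smallskip
We close with what is not proved here. The factor $N^\epsilon$ comes from a compactness argument. We have not removed it, even in the interior of the improving range. The proof also uses in an essential way that the points are integral and of bounded height. Do \eqref{e:graded} and \eqref{e:multi} hold for arbitrary finite subsets of the real group, with $|\Omega|^\epsilon$ in place of $N^\epsilon$?

Finally, when the frames have different degrees, Theorem~\ref{t:main} gives the minimum over frames, while Theorem~\ref{t:TW} and the size of the natural boxes suggest the maximum. Congruence subgroups detect the commutators of lowest degree, and boxes detect those of highest degree. The same gap prevents our argument from giving the sharp range for the averages along $n^k$ in $\Z$. Can the minimum in \eqref{e:main} be replaced by the maximum?

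\end{document}
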